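\documentclass[12pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Perfection is Undecidable]{Perfection is Undecidable for Finite Dimensional Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\cone}{cone}
\newcommand{\Lt}{\otimes^{\mathbb{L}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathcal{D}}

\theoremstyle{plain}
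\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{cons}[prop]{Construction}
\newtheorem{ex}[prop]{Example}
\newtheorem{remark}[prop]{Remark}

\begin{document}

\begin{abstract}
Tensoring with the semisimple quotient detects perfect modules over a finite dimensional algebra or differential graded algebra. We show that this test cannot be made effective. There is a single finite dimensional $\mathbb{Q}$-algebra over which finiteness of projective dimension is undecidable, and smoothness of finite dimensional differential graded algebras is undecidable. Over every field we also construct algebras of finite global dimension for which the global dimension is not bounded by any elementary function of the dimension.
\end{abstract}

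\maketitle

\tableofcontents

\section{Introduction}

A module $M$ over a finite dimensional algebra $\Lambda$ is a finite object, and any given term of its minimal projective resolution can be found by linear algebra. Whether the resolution stops is a question about infinitely many terms. The answer is recorded by the simples: $M$ is perfect exactly when $\Tor^\Lambda_i(M,\Lambda/\rad\Lambda)$ vanishes for large $i$. In \cite{Goo23}, Goodbody extended this test to finite dimensional differential graded algebras (fd DGAs) with separable semisimple quotient, using the radical introduced by Orlov in \cite{Orl20}. Smoothness of such a DGA is in turn equivalent to perfection of its finite dimensional modules \cite{Orl23}.

None of these statements says how far one has to compute before the answer is known. For monomial algebras there is a combinatorial description of resolutions \cite{GHZ85}. Over an algebra of finite finitistic dimension $n$, it is enough to compute $n+2$ terms. The little finitistic dimension conjecture \cite{Bas60} predicted that such an $n$ always exists, and it was recently disproved in \cite{OAI26}. This leaves the possibility of a bound which depends on the dimension of $M$, or of some other procedure altogether. Our first result rules out both.

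\begin{theorem}\label{introundec}
There is a finite dimensional $\mathbb{Q}$-algebra $\Lambda$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item No algorithm decides whether a given finite dimensional $\Lambda$-module has finite projective dimension.
\item There is no computable function $f$ such that $\pd M \leq f(\dim M)$ for every finite dimensional $\Lambda$-module $M$ of finite projective dimension.
\end{enumerate}
\end{theorem}

The reason is that projective resolutions can carry out arbitrary computations, at the rate of one step for every two syzygies. Counter machines are recalled in Definition \ref{machine}.

\begin{theorem}\label{intromachine}
Let $k$ be a field of characteristic zero and consider a machine with $r \geq 1$ counters. There is a finite dimensional $k$-algebra $\Lambda$, and an explicit finite dimensional module $M(\gamma)$ for each configuration $\gamma$, such that
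\[
\pd_\Lambda M(\gamma) = 2\tau(\gamma) + 4r.
\]
Here $\tau(\gamma) \in \mathbb{N} \cup \{\infty\}$ is the number of steps made by the machine when it is started at $\gamma$.
\end{theorem}

The counters are the highest weights of representations of $\mathfrak{gl}_2$, and the instructions are translation functors. The machine which just counts down to zero gives a short counterexample to the little finitistic dimension conjecture with five simples (Example \ref{findim}).

One can ask the same question about the algebra itself. Schofield \cite{Sch85} proved that there is a function $g$ such that every algebra of dimension at most $d$ and of finite global dimension has global dimension at most $g(d)$. His argument uses Noetherianity and gives no estimate. The problem of finding the size of $g$ is discussed by Happel and Zacharia in \cite{HZ13}. We are not aware of an earlier example in which the global dimension is finite and larger than the dimension. Set $\tow(0) = 0$ and $\tow(n+1) = 2^{\tow(n)}$.

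\begin{theorem}\label{introtower}
Let $k$ be any field. There are a constant $c$ and finite dimensional $k$-algebras $\Lambda_n$ for $n \geq 1$ such that
\[
\dim \Lambda_n \leq c^n \quad \text{ and } \quad \tow(n) \leq \gldim \Lambda_n < \infty.
\]
In particular, $g$ is not bounded by any tower of exponentials of fixed height.
\end{theorem}

We do not settle whether finiteness of global dimension is decidable for ordinary algebras. Once a differential is allowed, the corresponding problem is undecidable.

\begin{theorem}\label{introdga}
Let $k$ be a prime field. No algorithm decides whether a given fd DGA over $k$, concentrated in degrees $-1$, $0$ and $1$, is smooth.
\end{theorem}

We now indicate what is borrowed. Theorems \ref{intromachine} and \ref{introtower} both use a square zero extension to turn the iterates of a functor into a projective resolution. The homological algebra of these extensions is classical \cite{PR73, FGR75}, and it was put in derived form in \cite{MY20}. As far as we understand, the counterexample in \cite{OAI26} also comes from iterating a functor which kills modules after arbitrarily many steps, and we claim no originality for that strategy. Our proofs do not depend on that paper. Undecidability results for Hilbert series and global dimension of finitely presented graded algebras, which are in general infinite dimensional, go back to Anick \cite{Ani85}. The sources of the other ingredients are given where they are used.

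\section{Preliminaries on Square Zero Extensions}\label{prelims}

We work over a field $k$, and modules are right modules. For a DGA $A$ we write $\D(A)$ for the derived category. Its subcategories of perfect modules and of modules with finite dimensional total cohomology are $\D^{\perf}(A)$ and $\D_{\cf}(A)$. The DGA $A$ is smooth if it is perfect over $A^{op} \otimes_k A$. In algorithmic statements, algebras and modules are given by their structure constants.

We will use the classical form of the test for perfection. If $M$ is a nonzero finite dimensional module over a finite dimensional algebra $\Lambda$, then minimal resolutions show that
\begin{equation}\label{test}
\pd_\Lambda M = \sup \{ i \mid \Tor_i^\Lambda(M, \Lambda/\rad \Lambda) \neq 0 \}.
\end{equation}

Let $B$ be a finite dimensional algebra of finite global dimension, and let $X$ be a finite dimensional $B$-bimodule. The square zero extension $\Lambda = B \ltimes X$ is the algebra $B \oplus X$ in which $X$ is an ideal with $X^2 = 0$. We view $B$-modules as $\Lambda$-modules along the projection $\Lambda \to B$. Put
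\[
S = B/\rad B = \Lambda/\rad \Lambda \quad \text{ and } \quad F = - \Lt_B X \colon \D(B) \longrightarrow \D(B).
\]
The next lemma is well known (see \cite{PR73, MY20}). We give the short argument.

\begin{lemma}\label{torformula}
For every $B$-module $M$ and every $i \geq 0$,
\[
\Tor_i^\Lambda(M,S) \cong \bigoplus_{j=0}^{i} H^{j-i}(F^jM \Lt_B S).
\]
\end{lemma}

\begin{proof}
For $N \in \D(B)$ set $\Phi N = N \Lt_\Lambda B$. The exact sequence of $B$-$\Lambda$-bimodules $0 \to X \to \Lambda \to B \to 0$ gives a triangle
\[
FN \longrightarrow N \Lt_B \Lambda \longrightarrow N \longrightarrow
\]
in $\D(\Lambda)$. Applying $- \Lt_\Lambda B$ gives a triangle $\Phi FN \to N \to \Phi N \to$ in $\D(B)$. Its second map is split by the counit $\Phi N \to N$, so $\Phi N \simeq N \oplus \Phi FN[1]$. By induction
\[
\Phi M \simeq \bigoplus_{j=0}^{i} F^jM[j] \ \oplus \ \Phi F^{i+1}M[i+1].
\]
The last summand has cohomology only in degrees less than $-i$. Now apply $- \Lt_B S$ and take $H^{-i}$.
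\end{proof}

Suppose $N \in \D_{\cf}(B)$ is nonzero and has no cohomology in positive degrees. Define
\[
p(N) = \sup \{ i \mid H^{-i}(N \Lt_B S) \neq 0 \}.
\]
This is finite because $B$ has finite global dimension. It is nonnegative by the Nakayama Lemma applied to the top cohomology of $N$. If $N$ is a module, then $p(N) = \pd_B N$.

\begin{cor}\label{pdformula}
Let $\Lambda = B \ltimes X$ be as above.
\begin{enumerate}[label=(\roman*)]
\item If $M$ is a nonzero finite dimensional $B$-module, then
\[
\pd_\Lambda M = \sup \{ j + p(F^jM) \mid j \geq 0 \text{ and } F^jM \not\simeq 0 \}.
\]
\item Let $X^j$ be the $j$-fold derived tensor power of $X$ over $B$. If $X^j \not\simeq 0$ then $\gldim \Lambda \geq j$. If $X^j \simeq 0$ for some $j$, then $\gldim \Lambda < \infty$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) combines (\ref{test}) with Lemma \ref{torformula}. For (ii), apply (i) to $M = B$ and to $M = S$.
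\end{proof}

Our algebras $B$ will be truncations of graded algebras. Let $R = \bigoplus_{i \geq 0} R_i$ be a graded algebra with $R_0 = k$ and with each $R_i$ finite dimensional.

\begin{defn}\label{truncation}
For $m \geq 0$, let $R^{[m]}$ be the algebra of upper triangular matrices, indexed by $0, \dots, m$, with $(i,j)$ entry in $R_{j-i}$. Its diagonal idempotents are $e_0, \dots, e_m$. If $W$ is a graded $R$-bimodule and $s \in \mathbb{Z}$, let $W^{[m,s]}$ be the $R^{[m]}$-bimodule of all square matrices with $(i,j)$ entry in $W_{j-i+s}$.
\end{defn}

The algebra $R^{[m]}$ is triangular with $k$ on the diagonal, so it is smooth and has finite global dimension. Its modules are the graded $R$-modules concentrated in degrees $0, \dots, m$. Hence any graded $R$-module $N$ gives an $R^{[m]}$-module
\[
N_{[s,s+m]} = N_s \oplus \dots \oplus N_{s+m},
\]
and this defines an exact functor. We write $R(-i)$ for the free module on a generator of degree $i$. For $0 \leq i \leq m$ we have $R(-i)_{[0,m]} = e_iR^{[m]}$.

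\begin{lemma}\label{window}
Suppose a graded $R$-module $N$ has a resolution by graded free modules whose generators all lie in degrees $0, \dots, m$. Then for any graded bimodule $W$ and any $s$,
\[
N_{[0,m]} \Lt_{R^{[m]}} W^{[m,s]} \simeq (N \Lt_R W)_{[s,s+m]}.
\]
\end{lemma}

\begin{proof}
If $P \to N$ is such a resolution, then $P_{[0,m]}$ is a projective resolution of $N_{[0,m]}$. For $0 \leq i \leq m$ we have
\[
R(-i)_{[0,m]} \otimes_{R^{[m]}} W^{[m,s]} = e_i W^{[m,s]} = (R(-i) \otimes_R W)_{[s,s+m]}.
\]
A map $R(-i) \to R(-i')$ is left multiplication by an element of $R_{i-i'} = e_{i'}R^{[m]}e_i$, so these identifications are natural. Apply them to the terms of $P$.
\end{proof}

\section{Translation Functors}\label{translation}

In this section and the next, $k$ has characteristic zero. Translation functors are obtained by tensoring with a finite dimensional representation of a Lie algebra and then projecting to a central character (see \cite{BG80}). We realise a derived version of them by bimodules over a finite dimensional algebra. For this we use the homogenised enveloping algebra, as studied for $\mathfrak{sl}_2$ in \cite{LBS93}.

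Let $\g$ be a Lie algebra of finite dimension $m$. We regard representations of $\g$ as right modules over $U = U(\g)^{op}$. Let $U_{\leq i}$ be the Poincar\'e--Birkhoff--Witt filtration, and put
\[
R = \bigoplus_{i \geq 0} U_{\leq i}\, t^i \subseteq U[t].
\]
A finite dimensional representation $M$ gives a graded $R$-module $M[t] = \bigoplus_{i \geq 0} Mt^i$. It therefore gives an $R^{[m]}$-module
\[
M^\natural = M[t]_{[0,m]}
\]
of dimension $(m+1)\dim M$. The functor $M \mapsto M^\natural$ is exact.

\begin{lemma}\label{pdnatural}
The module $M[t]$ satisfies the hypothesis of Lemma \ref{window}. If $M \neq 0$, then $M^\natural$ has projective dimension $m$ over $R^{[m]}$.
\end{lemma}

\begin{proof}
By Lemma \ref{CE}, $M[t]$ has a graded free resolution with $j$-th term $M \otimes \bigwedge^j \g \otimes R(-j)$ for $0 \leq j \leq m$. This proves the first claim. The differentials have entries in $R_1$, so the truncation of this resolution to degrees $0, \dots, m$ is a minimal projective resolution of $M^\natural$. Its $m$-th term is nonzero.
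\end{proof}

\begin{cons}\label{bimodule}
Let $V$ be a finite dimensional representation of $\g$ and let $c \in U_{\leq 2}$ be a nonzero central element of $U$. We make $U \otimes V$ into a $U$-bimodule. On the left, $U$ acts by multiplication on the first factor. On the right, it acts by the tensor product of representations, so that
\[
(u \otimes v)x = ux \otimes v + u \otimes vx \quad \text{ for } x \in \g.
\]
Both actions respect the filtration $U_{\leq i} \otimes V$. Thus
\[
R_V = \bigoplus_{i \geq 0} (U_{\leq i} \otimes V)t^i
\]
is a graded $R$-bimodule, and it is free as a left module. The element $ct^2 \in R_2$ is central, so right multiplication by it is a map of bimodules $R_V(-2) \to R_V$. Let $W$ be its cokernel and set
\[
X(V,c) = W^{[m,2]}.
\]
This is a finite dimensional $R^{[m]}$-bimodule.
\end{cons}

\begin{prop}\label{translate}
Let $M$ be a finite dimensional representation of $\g$. Suppose that $c$ acts semisimply on $M \otimes V$, and let $N \subseteq M \otimes V$ be its kernel. Then
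\[
M^\natural \Lt_{R^{[m]}} X(V,c) \simeq N^\natural \oplus N^\natural[1].
\]
\end{prop}

\begin{proof}
The associated graded of $U \otimes V$ is $\Sym \g \otimes V$, and $x \in \g$ acts on it from the right by multiplication on the first factor. So $c$ acts by multiplication by its symbol, which is injective. It follows that $R_V(-2) \to R_V$ is injective, and $W$ is quasi-isomorphic to its cone.

Since $R_V$ is free on the left, $M[t] \Lt_R R_V \simeq M[t] \otimes_R R_V = (M \otimes V)[t]$. Therefore
\[
M[t] \Lt_R W \simeq \cone\Big( (M \otimes V)[t](-2) \xrightarrow{\ ct^2\ } (M \otimes V)[t] \Big).
\]
In degrees $2, \dots, m+2$ the source and target are both $(M \otimes V)^\natural$, and the map is induced by $c$. By Lemmas \ref{window} and \ref{pdnatural},
\[
M^\natural \Lt_{R^{[m]}} X(V,c) \simeq \cone\big( c \colon (M \otimes V)^\natural \to (M \otimes V)^\natural \big).
\]
By assumption $M \otimes V$ is the direct sum of $N$ and a subrepresentation on which $c$ is invertible. The result follows.
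\end{proof}

We apply this to $\mathfrak{gl}_2$. Let $L(\mu_1,\mu_2)$ be the irreducible representation of highest weight $(\mu_1,\mu_2)$, where $\mu_1 \geq \mu_2$ are integers. Write $L_a = L(a,0) = \Sym^a(k^2)$ for $a \geq 0$. The trace and the Capelli determinant
\[
h = E_{11} + E_{22}, \qquad \delta = (E_{11}+1)E_{22} - E_{21}E_{12}
\]
are central in $U(\mathfrak{gl}_2)$. Evaluating on a highest weight vector shows that they act on $L(\mu_1,\mu_2)$ by the scalars $\mu_1 + \mu_2$ and $(\mu_1+1)\mu_2$ respectively.

\begin{lemma}\label{gl2}
In each row of the following table $c$ acts semisimply on $L_a \otimes V$, with the kernel shown.
\[
\begin{array}{c|c|c|c|c}
 & V & c & \text{kernel if } a = 0 & \text{kernel if } a > 0 \\ \hline
\mathsf{inc} & L_1 & \delta & L_1 & L_{a+1} \\
\mathsf{dec} & L_1^\vee & \delta & 0 & L_{a-1} \\
\mathsf{zero} & k & h & L_0 & 0
\end{array}
\]
\end{lemma}

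\begin{proof}
The Clebsch--Gordan formula gives
\[
L_a \otimes L_1 \cong L(a+1,0) \oplus L(a,1), \qquad L_a \otimes L_1^\vee \cong L(a-1,0) \oplus L(a,-1),
\]
where $L(a,1)$ and $L(a-1,0)$ are omitted if $a = 0$. The element $\delta$ acts by zero on $L(a \pm 1,0)$. It acts by the nonzero scalar $\pm(a+1)$ on $L(a,\pm 1)$. Finally $h$ acts on $L_a$ by $a$.
\end{proof}

\section{Perfection and the Halting Problem}\label{halting}

\begin{defn}\label{machine}
A machine with $r$ counters is a finite directed graph in which each edge has one of the labels $\mathsf{inc}_i$, $\mathsf{dec}_i$ or $\mathsf{zero}_i$, for some $1 \leq i \leq r$. A configuration is a tuple $\gamma = (s;a_1,\dots,a_r)$, where $s$ is a vertex and $a_i \in \mathbb{N}$. An edge $s \to s'$ acts on $\gamma$ by replacing $s$ with $s'$, subject to the following rules.
\begin{enumerate}[label=(\roman*)]
\item An edge labelled $\mathsf{inc}_i$ always applies, and it increases $a_i$ by one.
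\item An edge labelled $\mathsf{dec}_i$ applies if $a_i > 0$, and it decreases $a_i$ by one.
\item An edge labelled $\mathsf{zero}_i$ applies if $a_i = 0$, and it leaves the counters unchanged.
\end{enumerate}
We require that at most one edge applies to each configuration. The machine halts when no edge applies. We write $\tau(\gamma)$ for the number of steps it makes when started at $\gamma$.
\end{defn}

\begin{theorem}[Minsky, Chapter 14 of \cite{Min67}]\label{minsky}
For every recursively enumerable set $\Sigma \subseteq \mathbb{N}$ there are a machine with two counters and a vertex $s_0$ such that $\tau(s_0;2^n,0) < \infty$ if and only if $n \in \Sigma$.
\end{theorem}

\begin{cons}\label{machinealgebra}
Fix a machine with $r$ counters and vertex set $Q$. Let $\g = \mathfrak{gl}_2^{\oplus r}$, so that $m = 4r$, and let $R$ be as in Section \ref{translation}. Put
\[
B = \prod_{s \in Q} R^{[m]}.
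\]
Suppose $e \colon s \to s'$ is an edge whose label concerns the $i$-th counter. The corresponding row of the table in Lemma \ref{gl2}, applied to the $i$-th summand of $\g$, gives a pair $(V_e,c_e)$. We make $X_e = X(V_e,c_e)$ into a $B$-bimodule by letting the factor $s$ act on the left and the factor $s'$ act on the right. Set
\[
X = \bigoplus_e X_e \quad \text{ and } \quad \Lambda = B \ltimes X.
\]
For a configuration $\gamma = (s;a_1,\dots,a_r)$, let $M(\gamma)$ be the module $(L_{a_1} \boxtimes \dots \boxtimes L_{a_r})^\natural$ over the factor $s$ of $B$. It has dimension $(4r+1)\prod_i (a_i+1)$.
\end{cons}

We can now prove Theorem \ref{intromachine}.

\begin{theorem}\label{runningtime}
For every configuration $\gamma$ we have $\pd_\Lambda M(\gamma) = 2\tau(\gamma) + 4r$.
\end{theorem}

\begin{proof}
We first compute $FM(\gamma)$, which is the direct sum of the complexes $M(\gamma) \Lt_B X_e$. An edge which does not start at $s$ contributes zero. For the other edges we use Proposition \ref{translate} and Lemma \ref{gl2}. They show that $e$ contributes zero if it does not apply to $\gamma$, and that it contributes $M(\gamma') \oplus M(\gamma')[1]$ if it takes $\gamma$ to $\gamma'$.

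Let $\gamma = \gamma_0, \gamma_1, \dots$ be the successive configurations of the machine. Since at most one edge applies at each step, induction gives
\[
F^jM(\gamma) \simeq
\begin{cases}
M(\gamma_j) \otimes_k (k \oplus k[1])^{\otimes j} & \text{ if } j \leq \tau(\gamma), \\
0 & \text{ if } j > \tau(\gamma).
\end{cases}
\]
By Lemma \ref{pdnatural}, $p(M(\gamma_j)) = 4r$. Hence $p(F^jM(\gamma)) = j + 4r$ for $j \leq \tau(\gamma)$. The result follows from Corollary \ref{pdformula} (i).
\end{proof}

\begin{ex}\label{findim}
Take one counter, one vertex and one loop labelled $\mathsf{dec}_1$. Then $\g = \mathfrak{gl}_2$ and $\Lambda = R^{[4]} \ltimes X(L_1^\vee,\delta)$ has five simples. The module $L_a^\natural$ has dimension $5(a+1)$ and projective dimension $2a+4$. So the little finitistic dimension of $\Lambda$ is infinite.
\end{ex}

\begin{proof}[Proof of Theorem \ref{introundec}]
Choose a set $\Sigma \subseteq \mathbb{N}$ which is recursively enumerable but not recursive. Apply Construction \ref{machinealgebra}, with $k = \mathbb{Q}$, to the machine given by Theorem \ref{minsky}. The structure constants of $M_n = M(s_0;2^n,0)$ can be computed from $n$, since they come from the action of $\mathfrak{gl}_2$ on symmetric powers. By Theorem \ref{runningtime}, $M_n$ has finite projective dimension if and only if $n \in \Sigma$. This proves (i).

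Suppose $f$ were a computable function as in (ii). Then $n \in \Sigma$ would imply
\[
\tau(s_0;2^n,0) \leq \pd M_n \leq f(\dim M_n).
\]
We could then decide whether $n \in \Sigma$ by running the machine for $f(\dim M_n) + 1$ steps. This is a contradiction.
\end{proof}

If the algebra is allowed to vary, the problem is already undecidable for simples.

\begin{cor}
No algorithm decides, given a finite dimensional $\mathbb{Q}$-algebra and a one dimensional module over it, whether the module has finite projective dimension.
\end{cor}

\begin{proof}
Consider the one point extension $\left(\begin{smallmatrix} k & M_n \\ 0 & \Lambda \end{smallmatrix}\right)$. Projective $\Lambda$-modules remain projective over it, and the first syzygy of the new simple is $M_n$. So this simple has projective dimension $\pd_\Lambda M_n + 1$.
\end{proof}

\section{Correspondences and Global Dimension}\label{global}

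In this section $k$ is any field, with algebraic closure $\bar{k}$. By Corollary \ref{pdformula} (ii), we need bimodules which are nilpotent, but only after a very large number of steps. It is no longer enough to follow some chosen modules. We therefore use bimodules coming from geometry, whose tensor powers can be described completely.

Let $Y$ be a finite product of copies of $\mathbb{P}^1_k$. Let $G = G_Y$ be the external tensor product of the bundles $\mathcal{O} \oplus \mathcal{O}(1)$ on the factors. By \cite{Bei78} and the K\"unneth formula, $G$ and $G^\vee$ are tilting bundles which generate the derived category of $Y$. The algebra $B_Y = \End(G)$ is a tensor product of Kronecker algebras, and it has finite global dimension. It acts on $G$ from the left and on $G^\vee$ from the right. A coherent sheaf $K$ on $Y \times Y$ gives a complex of $B_Y$-bimodules
\[
X_K = \mathrm{R}\Gamma\big(Y \times Y, K \otimes (G \boxtimes G^\vee)\big).
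\]

\begin{defn}
Let $\Gamma \subseteq Y \times Y$ be closed. A path of length $j$ in $\Gamma$ is a sequence $y_0, \dots, y_j \in Y(\bar{k})$ with $(y_{i-1},y_i) \in \Gamma(\bar{k})$ for $1 \leq i \leq j$. We write $\len(\Gamma)$ for the supremum of the lengths of paths in $\Gamma$.
\end{defn}

\begin{prop}\label{paths}
Suppose $K = K' \otimes (\mathcal{O} \boxtimes G)$ for a coherent sheaf $K'$ on $Y \times Y$, and let $j \geq 1$. Then $X_K^j \not\simeq 0$ if and only if $\Supp K$ has a path of length $j$.
\end{prop}

\begin{proof}
Evaluation gives a map $G^\vee \boxtimes^{\mathbb{L}}_{B_Y} G \to \mathcal{O}_\Delta$ on $Y \times Y$. The functor $\mathrm{R}\Gamma(- \otimes (G \boxtimes G^\vee))$ takes it to the multiplication $B_Y \Lt_{B_Y} B_Y \to B_Y$. This functor is conservative, so the map is a quasi-isomorphism.

Let $p_{i-1,i} \colon Y^{j+1} \to Y \times Y$ be the projections to consecutive factors, and set
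\[
P = p_{0,1}^\ast K' \Lt \cdots \Lt p_{j-1,j}^\ast K'.
\]
The K\"unneth formula and the previous paragraph give
\[
X_K^j \simeq \mathrm{R}\Gamma\Big(Y^{j+1}, P \otimes \big(G^{\boxtimes j} \boxtimes (G \otimes G^\vee)\big)\Big).
\]
As $\mathcal{O}$ is a summand of $G^\vee$, this complex has $\mathrm{R}\Gamma(P \otimes G^{\boxtimes (j+1)})$ as a summand. Since the dual of $G^{\boxtimes(j+1)}$ is a generator, $X_K^j \simeq 0$ if and only if $P \simeq 0$.

The variety $Y^{j+1}$ is smooth, so $P$ is a tensor product of perfect complexes. Its support is therefore the intersection of their supports. The $\bar{k}$-points of this intersection are the paths of length $j$ in $\Supp K' = \Supp K$.
\end{proof}

It remains to find correspondences whose length is finite and very large. We use a correspondence of length $t$ as a clock, which allows just enough time to check a number with $t$ binary digits. Nested counters of this kind are a standard device in complexity theory \cite{SM73}. Long chains of varieties arising from polynomial dynamics are studied in \cite{NY99}. The difficulty here is that paths must terminate from every starting point, while only closed conditions can be imposed.

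Let $\ell = 2$ if the characteristic of $k$ is not $2$, and let $\ell = 3$ otherwise. Let $\phi$ be the $\ell$-th cyclotomic polynomial. Put $Z = (\mathbb{P}^1)^4$, with affine coordinates $(q,x,w,z)$. We use primes for the coordinates on the second factor of $Z \times Z$.

\begin{defn}
The closed subsets $\Gamma_{\mathrm{tick}}$ and $\Gamma_{\mathrm{reset}}$ of $Z \times Z$ are defined by the multihomogenisations of the following equations.
\begin{align*}
\Gamma_{\mathrm{tick}} &: \quad q' = q, \quad x' = x, \quad w' = w^\ell, \quad (z - z'^2)(z - qz'^2) = 0. \\
\Gamma_{\mathrm{reset}} &: \quad \phi(w) = 0, \quad z = 1, \quad q' = q, \quad x' = qx, \quad w' = q, \quad z' = x'.
\end{align*}
For a closed subset $\Gamma \subseteq Y \times Y$, define a closed subset of $(Y \times Z) \times (Y \times Z)$ by
\[
\Gamma^+ = (\Gamma \times \Gamma_{\mathrm{tick}}) \cup \big((Y \times Y) \times \Gamma_{\mathrm{reset}}\big).
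\]
\end{defn}

\begin{lemma}\label{clock}
If $t = \len(\Gamma)$ is finite, then $2^t \leq \len(\Gamma^+) < \infty$.
\end{lemma}

\begin{proof}
Consider a path in $\Gamma^+$. Label each step as a tick or a reset according to which of the two subsets contains it, making a choice if both do. The coordinate $q$ is constant along the path. Consecutive ticks give a path in $\Gamma$, so there are at most $t$ of them in a row. It is therefore enough to bound the number of resets.

Call the part of the path between two consecutive resets a round. Suppose some round consists of $j \leq t$ ticks. At its start $w = q$ and $z = x$, and at its end $\phi(w) = 0$ and $z = 1$. Thus $q^{\ell^j}$ is a primitive $\ell$-th root of unity, so $q \in \bar{k}^\times$ has order $\ell^{j+1}$. In particular $j$ is determined by $q$, and it is the same for all rounds. Since $q \neq 0, \infty$, each of the equations $z = z'^2$, $z = qz'^2$ and $x' = qx$ is the graph of a morphism $\mathbb{P}^1 \to \mathbb{P}^1$. Working backwards from $z = 1$, we find that the value of $x$ during any round lies in
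\[
\{ q^a \mid 0 \leq a < 2^j \}.
\]
Each reset multiplies $x$ by $q$, and the order of $q$ is greater than $2^j$. So $2^j + 1$ consecutive rounds would give $2^j + 1$ distinct elements of this set, which is impossible. Hence there are at most $2^t + 1$ resets, and $\len(\Gamma^+) < \infty$.

For the lower bound, choose $q \in \bar{k}^\times$ of order $\ell^{t+1}$ and a path $y_0, \dots, y_t$ in $\Gamma$. For $0 \leq a < 2^t$ and $0 \leq i \leq t$ consider the point
\[
v_{a,i} = \big(y_i; \ q, \ q^a, \ q^{\ell^i}, \ q^{\lfloor a/2^i \rfloor}\big) \in (Y \times Z)(\bar{k}).
\]
Then $(v_{a,i},v_{a,i+1})$ is a tick for $i < t$. Also $(v_{a,t},v_{a+1,0})$ is a reset, where we define $v_{2^t,0}$ by the same formula. This gives a path of length $2^t(t+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introtower}]
Give $Z \times Z$, $\Gamma_{\mathrm{tick}}$ and $\Gamma_{\mathrm{reset}}$ their reduced structures. Tensor their structure sheaves with $\mathcal{O} \boxtimes G_Z$ and with a sufficiently high power of an ample line bundle on $Z \times Z$. Call the results $E_0$, $E_1$ and $E_2$ respectively. By Serre vanishing, the complexes $X_{E_i}$ have cohomology only in degree zero, so we may regard them as finite dimensional bimodules. Let $b$ be the largest of their three dimensions.

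Put $Y_n = Z^n$. Define coherent sheaves $K_n$ on $Y_n \times Y_n$ by $K_0 = 0$ and
\[
K_{n+1} = (K_n \boxtimes E_1) \oplus (E_0^{\boxtimes n} \boxtimes E_2).
\]
Each $K_n$ has the form required in Proposition \ref{paths}, and $\Supp K_{n+1} = (\Supp K_n)^+$. The variety $Y_0$ is a point and $\len(\Supp K_0) = 0$. By Lemma \ref{clock} and induction,
\[
\tow(n) \leq \len(\Supp K_n) < \infty.
\]

The K\"unneth formula gives
\[
X_{K_{n+1}} \simeq (X_{K_n} \otimes_k X_{E_1}) \oplus (\underbrace{X_{E_0} \otimes_k \dots \otimes_k X_{E_0}}_{n} \otimes_k X_{E_2}).
\]
So $X_{K_n}$ is a bimodule in degree zero, of dimension at most $nb^n$. Set
\[
\Lambda_n = B_{Y_n} \ltimes X_{K_n}.
\]
Then $\dim \Lambda_n \leq 256^n + nb^n \leq c^n$ for a suitable constant $c$. By Proposition \ref{paths} and Corollary \ref{pdformula} (ii), $\tow(n) \leq \gldim \Lambda_n < \infty$.

It follows that $g(d) \geq \tow(\lfloor \log_c d \rfloor)$ for $d \geq c$. The right hand side eventually exceeds every tower of exponentials in $d$ of fixed height.
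\end{proof}

\section{Smoothness of Finite Dimensional DGAs}\label{dgas}

Neeman, Ranicki and Schofield \cite{NRS04} showed that every finitely presented algebra is Morita equivalent to a universal localisation of a finite dimensional algebra. A DG version of this idea is used by Efimov in \cite{Efi20}. We look at the endomorphism DGA of the complexes which are killed by such a localisation.

\begin{cons}\label{dgacons}
Let $C = k\langle x_1, \dots, x_n \rangle/(f_1, \dots, f_s)$ be a finitely presented algebra, possibly zero. After adding generators we may assume that each $f_j$ has degree at most two. Let $\tilde{f}_j$ be the homogeneous quadratic polynomial obtained from $f_j$ by inserting a new variable $t$. Put
\[
R = k\langle t, x_1, \dots, x_n \rangle/(tx_i - x_it, \ \tilde{f}_j) \quad \text{ and } \quad B = R^{[2]}.
\]
Consider the two term complex of projective $B$-modules
\[
N = \cone(e_1B \xrightarrow{\,t\,} e_0B) \oplus \cone(e_2B \xrightarrow{\,t\,} e_1B),
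\]
and let $A_C = \End_B(N)$ be its endomorphism DGA. This is a fd DGA concentrated in degrees $-1$, $0$ and $1$. Its structure constants can be computed from the presentation of $C$.
\end{cons}

Call a $B$-module $M = M_0 \oplus M_1 \oplus M_2$ local if both of the maps $t \colon M_0 \to M_1$ and $t \colon M_1 \to M_2$ are bijective. Identifying the three spaces by means of $t$ gives an equivalence between local $B$-modules and $C$-modules. For $P \in \D(B)$, the complex $\RHom_B(N,P)$ is a shift of the sum of the cones of $t \colon P_0 \to P_1$ and $t \colon P_1 \to P_2$. Hence
\begin{equation}\label{local}
\RHom_B(N,P) \simeq 0 \iff H^i(P) \text{ is local for every } i.
\end{equation}

\begin{prop}\label{smoothiffzero}
Suppose $C$ has no nonzero finite dimensional modules. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $C = 0$.
\item $A_C$ is smooth.
\item $\D_{\cf}(A_C) = \D^{\perf}(A_C)$.
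\end{enumerate}
\end{prop}

\begin{proof}
Write $A = A_C$. If $C = 0$, then (\ref{local}) shows that $N$ is a compact generator of $\D(B)$. So $A$ is derived Morita equivalent to the smooth algebra $B$. Smoothness is Morita invariant \cite{LS14}, and so (i) implies (ii).

Suppose $A$ is smooth and $M \in \D_{\cf}(A)$. Then $M \simeq M \Lt_A A$ lies in $\thick(M \otimes_k A) \subseteq \D^{\perf}(A)$. The reverse inclusion holds because $A$ is finite dimensional. So (ii) implies (iii).

Now assume (iii). Then $\RHom_B(N,B)$ is a perfect $A$-module. Let $P$ be the cone of the counit
\[
\RHom_B(N,B) \Lt_A N \longrightarrow B.
\]
The source lies in $\thick(N)$, so $P$ has finite dimensional cohomology. Also $\RHom_B(N,P) \simeq 0$. By (\ref{local}), the cohomology modules of $P$ correspond to finite dimensional $C$-modules, and so they vanish. Hence $B \in \thick(N)$. A local module $M$ satisfies $\RHom_B(N,M) \simeq 0$, and therefore $M \simeq \RHom_B(B,M) \simeq 0$. Thus $C$ has no nonzero modules, which gives (i).
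\end{proof}

\begin{proof}[Proof of Theorem \ref{introdga}]
By the Novikov--Boone Theorem \cite{Boo59}, there is a finitely presented group $H$ with undecidable word problem. For a word $w$ in its generators, let $C_w$ be the algebra obtained from $kH$ by adjoining generators $a, b, u_1, u_2, v_1, v_2$ subject to
\[
a(w-1)b = 1 \quad \text{ and } \quad u_iv_j = \delta_{ij} \quad (1 \leq i,j \leq 2).
\]
The second set of relations makes the vector space $M \oplus M$ a retract of $M$, for every $C_w$-module $M$. So $C_w$ has no nonzero finite dimensional modules.

If $w = 1$ in $H$, then $C_w = 0$. Suppose $w \neq 1$, and let $M$ be a free $kH$-module of countably infinite rank. Then $M$ has countably infinite dimension and $w - 1$ acts on it with infinite rank. So there are linear operators $a$ and $b$ on $M$ satisfying the first relation. An isomorphism of vector spaces $M \cong M \oplus M$ provides the operators $u_i$ and $v_j$. This makes $M$ a nonzero $C_w$-module, so $C_w \neq 0$.

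By Proposition \ref{smoothiffzero}, $A_{C_w}$ is smooth if and only if $w = 1$ in $H$. Since $A_{C_w}$ can be computed from $w$, an algorithm for smoothness would solve the word problem in $H$.
\end{proof}

\begin{remark}
The same proof shows that it is undecidable whether a fd DGA $A$ satisfies $\D_{\cf}(A) = \D^{\perf}(A)$. We do not know whether Theorem \ref{introdga} holds for algebras concentrated in degree zero, or whether Schofield's function has a computable upper bound. Our proof of Theorem \ref{introundec} uses characteristic zero, through Lemma \ref{gl2}.
\end{remark}

\appendix

\section{The Homogenised Chevalley--Eilenberg Resolution}

The following standard fact was used in Lemma \ref{pdnatural}. We keep the notation of Section \ref{translation}.

\begin{lemma}\label{CE}
For every finite dimensional representation $M$ of $\g$ there is an exact sequence of graded $R$-modules
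\[
0 \to M \otimes \textstyle\bigwedge^m \g \otimes R(-m) \to \dots \to M \otimes \g \otimes R(-1) \to M \otimes R \to M[t] \to 0.
\]
\end{lemma}

\begin{proof}
The algebra $U$ is the enveloping algebra of the opposite Lie algebra of $\g$. Consider the augmented Chevalley--Eilenberg complex of right $U$-modules $M \otimes \bigwedge^\bullet \g \otimes U \to M$ (see Chapter XIII of \cite{CE56}). Its differential sends $v \otimes x_1 \wedge \dots \wedge x_j \otimes u$ to a signed sum of terms of three kinds:
\begin{gather*}
v \otimes x_1 \wedge \dots \widehat{x_a} \dots \wedge x_j \otimes x_au, \qquad vx_a \otimes x_1 \wedge \dots \widehat{x_a} \dots \wedge x_j \otimes u, \\
v \otimes [x_a,x_b] \wedge x_1 \wedge \dots \widehat{x_a} \dots \widehat{x_b} \dots \wedge x_j \otimes u.
\end{gather*}
Filter this complex by letting the $i$-th step be
\[
M \otimes \textstyle\bigwedge^j \g \otimes U_{\leq i-j}
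\]
in homological degree $j$. On the target $M$, the $i$-th step is $M$ for $i \geq 0$ and is zero for $i < 0$. Terms of the first kind preserve the filtration degree, and the other terms lower it.

By the Poincar\'e--Birkhoff--Witt Theorem, the associated graded complex is the tensor product of $M$ with the augmented Koszul complex $\bigwedge^\bullet \g \otimes \Sym \g \to k$. This is exact. By induction on $i$, every step of the filtration is exact. The required sequence is the direct sum of these steps, with the $i$-th step placed in degree $i$.
\end{proof}

\end{document}
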